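\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}

\title{Kodaira fibrations without sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Kodaira fibration is a smooth, non-isotrivial family of projective curves over a projective curve. We show that in every fiber genus $g\geq 3$ there are Kodaira fibrations with no continuous section. More precisely, the integers that occur as the divisibility of the fiber class are exactly the divisors of $g-1$, and each occurs with monodromy of finite index in the mapping class group. The main step realizes certain torsion classes in the second homology of a finite cover of $\mathcal{M}_g$ as differences of complete algebraic curves.

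We also give a Kodaira fibration with primitive fiber class and no continuous section. Finally, in every genus $g\geq 3$ we give Kodaira fibrations that have no holomorphic section after any finite \'etale base change.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the obstructions to sections of complete families of smooth complex curves. Among smooth surface bundles, examples without sections can be written down using relations in the mapping class group. Holomorphic families are rigid, and their monodromy cannot be prescribed in this way. We show that the topological obstruction nevertheless occurs for them, in every genus and with every order that is numerically possible.

\subsection{Sections of Kodaira fibrations}
We work over $\C$. A \emph{Kodaira fibration of genus $g$} is a smooth morphism $f\colon X\to B$ from a projective surface to a smooth connected projective curve, whose fibers are connected curves of genus $g$ that are not all isomorphic. The first examples are due to Kodaira and Atiyah \cite{Ko,At}. One always has $g\geq 3$, and $B$ has genus at least $2$ \cite{Kas}. If $\Sigma$ is a fiber, then $f$ has a continuous section exactly when the sequence
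\begin{equation}\label{eq:pi1}
1\to\pi_1(\Sigma)\to\pi_1(X)\to\pi_1(B)\to 1
\end{equation}
splits \cite{Hi}. The first obstruction to a splitting is the \emph{index}
$$\ind(f)=[H_2(B,\Z):f_*H_2(X,\Z)].$$
By Poincar\'e duality, this is the divisibility of the fiber class in $H^2(X,\Z)/\text{torsion}$. A fibration with a continuous section has index $1$.

\begin{question}\label{q:section}
Does every Kodaira fibration have a continuous section? Which indices occur in genus $g$?
\end{question}

Following \cite{Br}, a \emph{holomorphic multisection} of $f$ is a finite \'etale cover $B'\to B$ together with a $B$-morphism $B'\to X$. The classical examples all have one, coming from their ramification curves. The holomorphic form of Mess's problem on multisections of surface bundles \cite[Problem 2.17]{Ki} is the following.

\begin{question}\label{q:multi}
Does every Kodaira fibration have a holomorphic multisection?
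\end{question}

We answer both questions.

\subsection{Main results}
\subsubsection{Topological results}
Write $\Mod_g$ for the mapping class group of genus $g$.

\begin{theorem}\label{thm:index}
Let $g\geq 3$ and $d\geq 1$. A Kodaira fibration of genus $g$ and index $d$ exists if and only if $d$ divides $g-1$. In that case there is one whose monodromy group has finite index in $\Mod_g$.
\end{theorem}

\begin{corollary}
For every $g\geq 3$ there is a Kodaira fibration of genus $g$ with no continuous section. For it, sequence \eqref{eq:pi1} does not split.
\end{corollary}

The index is not the only obstruction.

\begin{theorem}\label{thm:indexone}
There is a Kodaira fibration of index $1$ with no continuous section.
\end{theorem}

\subsubsection{Holomorphic results}

\begin{theorem}\label{thm:multi}
For every $g\geq 3$ there is a Kodaira fibration of genus $g$ with no holomorphic multisection.
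\end{theorem}

This theorem concerns holomorphic multisections only. We make no claim about smooth multisections of these examples.

\subsubsection{Complete curves and torsion cycles}
Theorem \ref{thm:index} rests on a statement that has nothing to do with moduli. Let a cyclic group $G$ act on a smooth variety $M$ that has a compactification with small boundary. A loop in the fixed locus, together with a generator of $G$, defines a torus in the homotopy quotient $M_{hG}$. The class of this torus is torsion. Theorem \ref{thm:curves} shows that a cohomology class which detects the torus is also detected by complete curves in the stack $[M/G]$. The curves are chosen to have $|G|$-fold contact with the fixed locus, and the torus records the choice of a root of their equation along it.

\subsection{Relation to previous work}
Xu \cite{Xu} formulated a topological section conjecture for Kodaira fibrations. Using a construction of Lee and Serv\'an, he showed that \eqref{eq:pi1} can split when there is no algebraic section. Bregman \cite{Br} showed that every monodromy group of a Kodaira fibration is realized by one with a holomorphic section. Thus the monodromy group alone cannot answer either question above. We know of no earlier Kodaira fibration that was shown to have no continuous section, or no holomorphic multisection.

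The cohomology class that governs the index is due to Morita \cite{Mo}. A smooth surface bundle without a section was found by Endo; see \cite{Hi}. Li, Litt, Salter and Srinivasan \cite[\S5.1]{LLSS} constructed bundles over the torus on which Morita's class has order $g-1$. These cannot be Kodaira fibrations, since the base is a torus. We use their bundle, and Lemma \ref{lem:torus} is their computation.

Theorem \ref{thm:indexone} uses the standard device of twisting an \'etale cover. The proof of Theorem \ref{thm:multi} uses the variational method of Clemens and Ein \cite{Cl,Ein}, and ends with Hubbard's theorem \cite{Hu} on the Teichm\"uller curve. The idea of detecting sections over a large base on general curves appears in \cite{GHMS}. For the failure of virtual splitting over $\mathcal{M}_g$ itself, see \cite{CS}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects facts on the index, on finite covers of $\mathcal{M}_g$, and on Bertini theorems. Section \ref{sec:curves} proves the result on complete curves. In Section \ref{sec:cont} we deduce Theorem \ref{thm:index} and prove Theorem \ref{thm:indexone}. Section \ref{sec:multi} proves Theorem \ref{thm:multi} and is independent of Sections \ref{sec:curves} and \ref{sec:cont}.

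\section{Preliminaries}\label{sec:prelim}

\subsection{The index}
Let $q\colon E\to Y$ be a bundle with fiber a closed oriented surface $\Sigma$, and let $\eta\in H^1(\Sigma,\Z/n)$ be invariant under monodromy. Its \emph{transgression} in the Serre spectral sequence is a class
$$\beta=d_2\eta\in H^2(Y,\Z/n).$$
This class is compatible with base change and satisfies $q^*\beta=0$. A multiple $k\beta$ vanishes exactly when $k\eta$ extends to $E$.

\begin{lemma}\label{lem:index}
Let $f\colon X\to B$ be a Kodaira fibration of genus $g$.
\begin{enumerate}
\item $\ind(f)$ divides $g-1$.
\item If $\beta\in H^2(B,\Z/n)$ is a transgression, the order of $\langle\beta,[B]\rangle\in\Z/n$ divides $\ind(f)$.
\item Let $B'\to B$ be a branched cover of degree $m$ that is surjective on $\pi_1$. The pullback of $f$ to $B'$ has index $\ind(f)/\gcd(m,\ind(f))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=\ind(f)$, and write the fiber class as $dA$ modulo torsion. Then $A^2=0$, so $K_X\cdot A$ is even by Wu's formula. Adjunction gives $2g-2=d\,(K_X\cdot A)$, which proves (1). Part (2) follows from $f^*\beta=0$.

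For (3), use the natural exact sequence
\begin{equation}\label{eq:five}
H_2(X,\Z)\to H_2(B,\Z)\xrightarrow{\ \partial\ }H_1(\Sigma,\Z)_{\pi_1(B)}.
\end{equation}
It shows that $d$ is the order of $\partial[B]$. The base change leaves the group on the right unchanged and replaces $\partial[B]$ by $m\,\partial[B]$.
\end{proof}

\subsection{Finite covers of $\mathcal{M}_g$}\label{ss:moduli}
Let $g\geq3$, let $\TT_g$ be Teichm\"uller space, and let $\Gamma\subset\Mod_g$ be a torsion-free subgroup of finite index. Then $M=\TT_g/\Gamma$ is a smooth quasi-projective variety with a universal curve $\mathcal{C}\to M$.

Let $M^*$ be the normalization in $\C(M)$ of the Satake compactification of the coarse space $M_g$. We use the following standard facts; see \cite[Chapter 2]{HM}.
\begin{itemize}
\item $M^*$ is a normal projective variety that contains $M$ as an open subset.
\item $M^*\setminus M$ has codimension at least $2$.
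\item Some power of the determinant $\lambda$ of the Hodge bundle extends to an ample line bundle on $M^*$.
\end{itemize}
The normalizer of $\Gamma$ acts on $M$, $\mathcal{C}$ and $M^*$.

We also need three facts about a nontrivial element of finite order in $\Mod_g$ \cite{FM,HM}. Its order is at most $4g+2$. It acts nontrivially on $H_1(\Sigma,\Z/\ell)$ for $\ell\geq3$. Its fixed locus in $\TT_g$ has codimension at least $2$, unless $g=3$ and it is a hyperelliptic involution.

\subsection{Bertini theorems}
Besides the usual statements on smoothness and normality of general members of a linear system, we use the following.

\begin{theorem}[{\cite[Theorem 1.1]{FL}}]\label{thm:bertini}
Let $V$ be a normal irreducible variety and $\psi\colon V\to\PP^N$ a morphism. Let $L\subset\PP^N$ be a general linear subspace of codimension less than $\dim\psi(V)$. Then $\psi^{-1}(L)$ is irreducible, and $\pi_1(\psi^{-1}(L))\to\pi_1(V)$ is surjective.
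\end{theorem}

Recall also that a dense Zariski-open subset of a normal variety surjects onto it on $\pi_1$.

\section{Complete curves of prescribed degree}\label{sec:curves}

\subsection{The statement}
Let $G=\langle\sigma\rangle$ be cyclic of order $n\geq2$. For a $G$-space $Y$, write $Y_{hG}=(Y\times EG)/G$. Let $\chi\in H^1(BG,\Z/n)$ be the class with $\chi(\sigma)=1$.

Let $G$ act on a normal projective variety $M^*$ of dimension at least $3$, preserving a smooth open subset $M$. Fix a class $\beta\in H^2(M_{hG},\Z/n)$ and a connected component $F$ of $M^G$. Then $F$ is smooth and $F_{hG}=F\times BG$. By the K\"unneth formula,
\begin{equation}\label{eq:kunneth}
\beta|_{F\times BG}=\beta_1\times1+\theta\times\chi+1\times\beta_2,\qquad \theta\in H^1(F,\Z/n).
\end{equation}
For a loop $\gamma$ in $F$, the value of $\beta$ on the torus $\gamma\times\sigma$ is $\pm\theta(\gamma)$.

Suppose $\widetilde B$ is a smooth projective curve with a free action of $G$ and an equivariant morphism to $M$. Then $B=\widetilde B/G\simeq\widetilde B_{hG}$ maps to $M_{hG}$, and we put
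$$\deg_\beta B=\langle\beta,[B]\rangle\in\Z/n.$$

\begin{theorem}\label{thm:curves}
Suppose that $M^*\setminus M$ and the locus in $M$ where $G$ does not act freely both have codimension at least $2$. Suppose also that $\theta\colon\pi_1(F)\to\Z/n$ is surjective. Then for every $c\in\Z/n$ there are a smooth connected projective curve $\widetilde B$ with a free $G$-action and a nonconstant equivariant morphism $\widetilde B\to M$ such that
\begin{enumerate}
\item $\deg_\beta(\widetilde B/G)=c$, and
\item $\pi_1(\widetilde B)\to\pi_1(M)$ is surjective.
\end{enumerate}
\end{theorem}

We keep these hypotheses for the rest of the section.

\subsection{Reduction to a surface}

\begin{proposition}\label{prop:surface}
There are a normal projective surface $\widetilde S$ with a $G$-action, a finite equivariant morphism $u\colon\widetilde S\to M^*$, and an irreducible curve $\widetilde D\subset\widetilde S$ with the following properties.
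\begin{enumerate}
\item $u^{-1}(M^*\setminus M)$ is finite.
\item $G$ fixes $\widetilde D$ pointwise, and acts freely outside the union of $\widetilde D$ and a finite set.
\item Every small enough dense open subset of $\widetilde D$ maps to $F$, and $\theta$ is surjective on its fundamental group.
\item Every small enough dense open subset of $\widetilde S$ surjects onto $M$ on $\pi_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\theta\neq0$, we have $\dim F\geq1$. By Theorem \ref{thm:bertini} there is a smooth irreducible curve $Z\subset F$ on whose fundamental group $\theta$ is surjective. Let $\overline Z$ be its closure in $M^*$.

The group $G$ acts on the regular local ring $\OO_{M,Z}$, and trivially on its residue field $\C(Z)$. Choose a regular system of parameters $x_1,\dots,x_r$ with
$$\sigma^*x_i=\zeta^{w_i}x_i,\qquad \zeta=e^{2\pi i/n},\quad 1\leq w_i\leq n.$$
Let $v$ be the monomial valuation with $v(x_i)=w_i$. It is divisorial and $G$-invariant. Its residue field is purely transcendental over $\C(Z)$, generated by the Laurent monomials of weight zero. These monomials are invariant, so $G$ acts trivially on the residue field.

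Let $w$ be a common multiple of the $w_i$. Let $M'\to M^*$ be the normalized blow-up of the ideal sheaf $\{v\geq w\}$. This morphism is equivariant, and it is an isomorphism outside $\overline Z$. Over the generic point of $Z$ it is the weighted blow-up with weights $w_i$. Hence exactly one prime divisor $E\subset M'$ dominates $\overline Z$, namely the center of $v$. Any other exceptional divisor maps to a point. The divisor $E$ is fixed pointwise by $G$. Since $\C(Z)$ is algebraically closed in $\C(E)$, the class $\theta$ is surjective on $\pi_1$ of a smooth dense open subset of $E$ lying over $Z$.

Embed $M'/G$ in a projective space. Let $S'\subset M'$ be the preimage of a general linear subspace of codimension $\dim M-2$. It is a normal irreducible $G$-stable surface. Apply Theorem \ref{thm:bertini} to the normalization of $E$ and to the open subset just mentioned. We find that $D'=S'\cap E$ is an irreducible curve, and that $\theta$ is surjective on $\pi_1$ of its small dense open subsets. In particular $D'$ dominates $\overline Z$.

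Let $\widetilde S$ be the normalization of the image of $S'$ in $M^*$. Then $S'\to\widetilde S$ is birational and does not contract $D'$. Let $\widetilde D$ be the image of $D'$. It is fixed pointwise and satisfies (3).

The surface $S'$ meets any given closed subset of codimension at least $2$ in a finite set. So a curve in $S'$ other than $D'$ is either contracted in $M^*$, or has its general point in the part of $M\setminus\overline Z$ where $G$ acts freely. This gives (1) and (2). Finally, (4) follows from Theorem \ref{thm:bertini} applied to $M\setminus\overline Z\subset M'$.
\end{proof}

Let $S=\widetilde S/G$, and let $D\subset S$ be the image of $\widetilde D$ with its reduced structure. Choose a finite set $P\subset S$ that contains the singular points of $S$ and $D$, the images of the singular points of $\widetilde S$, and the images of the finite sets in (1) and (2). Put $S^\circ=S\setminus P$ and $D^\circ=D\setminus P$.

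Over $S^\circ$, the map $\widetilde S\to S$ is a cyclic cover of smooth surfaces. It is totally branched along $D^\circ$ and \'etale elsewhere. We identify $D^\circ$ with its preimage and regard $\theta$ as a surjection
$$\theta\colon H_1(D^\circ,\Z/n)\to\Z/n.$$

\subsection{Curves with $n$-fold contact}
Consider the finite group
$$\Xi=H^1(D,D\cap P;\mu_n)\cong H^1_c(D^\circ,\Z/n)\cong H_1(D^\circ,\Z/n).$$
The last isomorphism is Poincar\'e duality. An element $\xi\in\Xi$ is a $\mu_n$-torsor on $D$ with a trivialization over $D\cap P$. It defines a line bundle $\tau_\xi$ on $D$, an isomorphism $\tau_\xi^{\otimes n}\cong\OO_D$, and a compatible trivialization of $\tau_\xi$ over $D\cap P$.

Let $L$ be a sufficiently high power of an ample line bundle on $S$. By Serre vanishing and Bertini's theorem, we may make the following choices.

First choose $h_0\in H^0(D,L)$ whose zeros are simple and lie in $D^\circ$. For $\xi\neq0$, choose $h_\xi\in H^0(D,L\otimes\tau_\xi)$ with
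$$h_\xi/h_0=1\quad\text{on }D\cap P,$$
and with simple zeros, distinct from those of $h_0$.

Next, the restriction $H^0(S,L^{n})\to H^0(D,L^n)$ is surjective. The sheaf $L^n\otimes\mathcal I_D$ is globally generated, and its sections embed $S\setminus D$. For each $\xi$, starting with $\xi=0$, choose a general section
$$s_\xi\in H^0(S,L^n)\quad\text{with}\quad s_\xi|_D=h_\xi^n.$$
Let $B_\xi$ be its zero locus, and let $\widetilde B_\xi$ be the normalization of its preimage in $\widetilde S$.

\begin{lemma}\label{lem:contact}
The curve $B_\xi$ is smooth and lies in $S^\circ$. The curve $\widetilde B_\xi$ is connected, and $G$ acts freely on it. The map $\widetilde B_\xi\to M$ is nonconstant and surjective on $\pi_1$.
\end{lemma}

\begin{proof}
The curve $B_\xi$ misses $D\cap P$ because $h_\xi$ does not vanish there. It misses the rest of $P$, and is smooth outside $D$, by generality. At a zero of $h_\xi$ we can change $ds_\xi$ by an arbitrary conormal vector to $D$. So $B_\xi$ is smooth there too.

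A local equation $t$ of $D$ vanishes to order exactly $n$ on $B_\xi$ at each point of $B_\xi\cap D$. The cover is locally given by $y^n=t$, so $\widetilde B_\xi\to B_\xi$ is \'etale.

Now apply Theorem \ref{thm:bertini} to the preimage of $S^\circ\setminus D$ in $\widetilde S$, with the linear system spanned by $s_\xi$ and $H^0(L^n\otimes\mathcal I_D)$. Together with Proposition \ref{prop:surface}(4), this gives connectedness and surjectivity on $\pi_1$. The map to $M$ is nonconstant because $u$ is finite.
\end{proof}

\subsection{Comparing degrees}
Let $\varepsilon\in G=\Z/n$ be the monodromy of $\widetilde S\to S$ around a positive meridian of $D^\circ$. It is a unit.

\begin{proposition}\label{prop:degree}
View $\xi\in\Xi$ as an element of $H_1(D^\circ,\Z/n)$. Then, with a sign independent of $\xi$,
$$\deg_\beta B_0-\deg_\beta B_\xi=\pm\,\varepsilon\,\theta(\xi).$$
\end{proposition}

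\begin{proof}
We may assume $\xi\neq0$.

\emph{Step 1: a bordism.} The curves $B_0$ and $B_\xi$ meet transversally and away from $D\cup P$. After blowing up their common points, $\varphi=s_\xi/s_0$ becomes a morphism to $\PP^1$. The points $0$ and $\infty$ are regular values of $\varphi$ and do not lie in $\varphi(P)$.

Let $J$ be a general closed ray from $0$ to $\infty$. It avoids $1$, the set $\varphi(P)$, and the critical values of $\varphi$. Its interior also avoids the critical values of $\varphi|_{D^\circ}$. So $W=\varphi^{-1}(J)$ is a compact oriented $3$-manifold with
$$\partial W=B_0-B_\xi.$$

The set $\Lambda=W\cap D$ is a graph in $D^\circ$. Its vertices are the zeros of $h_\xi$ and $h_0$, and they lie on $\partial W$. Since $\varphi|_D=(h_\xi/h_0)^n$, there are $n$ edges at each vertex. Orient the edges from the zeros of $\varphi$ to its poles. Then $\Lambda$ is a cycle modulo $n$.

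Along the interior of an edge, $\varphi$ and a local equation of $D$ are holomorphic coordinates. So $W$ is transverse to $D$ there. Moreover, the oriented meridian $m_e$ of an edge $e$ in $W$ is a meridian of $D$, with the same sign for all $e$.

\emph{Step 2: the class of $\Lambda$ is $\pm\xi$.} On $D\setminus\Lambda$ the function $\varphi$ takes values in $\PP^1\setminus J$. Let $\varphi^{1/n}$ be its composite with the branch of the $n$-th root that equals $1$ at $1$. Then
$$h_\xi/(h_0\varphi^{1/n})$$
is a section of $\tau_\xi$ over $D\setminus\Lambda$ whose $n$-th power is $1$. In other words, it is a section of the torsor $\xi$. It agrees with the given trivialization on $D\cap P$. It jumps by the same factor $\zeta^{\pm1}$ across each oriented edge. Hence $\xi$ is Poincar\'e dual to $\pm\Lambda$.

\emph{Step 3: localization near $\Lambda$.} Put $\widetilde W=W\times_S\widetilde S$. This is a $G$-space with an equivariant map to $M$. The action has fixed set $\Lambda$ and is free elsewhere.

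All these sets are semialgebraic, so we may triangulate $(W,\Lambda)$. Let $N$ be a regular neighborhood of $\Lambda$ in $W$. It meets $\partial W$ in one disc around each vertex. Let $R=\partial N$, a closed oriented surface, and let
$$Y=\partial W\cup\overline{W\setminus N}.$$
The only points of $\Lambda$ in $Y$ are the vertices. Away from them, $\widetilde W\to W$ restricts to a principal $G$-bundle over $Y$. By Lemma \ref{lem:contact} this extends to a principal $G$-bundle $\widetilde Y\to Y$, with an equivariant map $\widetilde Y\to\widetilde W$. We obtain a map $Y\to M_{hG}$ that restricts to the given maps on $B_0$ and $B_\xi$.

The $3$-chain $\overline{W\setminus N}$ shows that $[B_0]-[B_\xi]=[R]$ in $H_2(Y,\Z)$. Therefore
$$\deg_\beta B_0-\deg_\beta B_\xi=\langle\beta,[R]\rangle.$$

\emph{Step 4: evaluation on $R$.} The preimage of $N$ in $\widetilde W$ is a regular neighborhood of the fixed subcomplex $\Lambda$. So it deformation retracts equivariantly onto $\Lambda$. Hence $R\to M_{hG}$ is homotopic to a composite
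$$R\xrightarrow{(\rho,\kappa)}\Lambda\times BG\longrightarrow F\times BG.$$
Here $\rho$ is the retraction, and $\kappa\in H^1(R,\Z/n)$ classifies the restriction of $\widetilde Y$ to $R$.

In \eqref{eq:kunneth}, the term $\beta_1$ contributes nothing because $\Lambda$ is a graph. The term $\beta_2$ contributes nothing because $H_2(BG,\Z)=0$.

Represent $\theta|_\Lambda$ by a cochain $e\mapsto\theta_e$ on the oriented edges. Then $\rho^*\theta$ is Poincar\'e dual on $R$ to $\pm\sum_e\theta_e m_e$. By Step 1, $\kappa(m_e)=\pm\varepsilon$, with the same sign for all $e$. Thus
$$\langle\beta,[R]\rangle=\langle\rho^*\theta\cup\kappa,[R]\rangle=\pm\varepsilon\sum_e\theta_e=\pm\varepsilon\,\theta(\Lambda).$$
Step 2 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
The map $\theta\colon H_1(D^\circ,\Z/n)\to\Z/n$ is surjective, and $\varepsilon$ is a unit. By Proposition \ref{prop:degree}, the degrees $\deg_\beta B_\xi$ take every value in $\Z/n$. The remaining assertions are Lemma \ref{lem:contact}.
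\end{proof}

\section{Continuous sections}\label{sec:cont}

\subsection{A bundle over the torus}
Fix $g\geq3$ and put $n=g-1$. On a closed surface of genus $2$, choose oriented simple closed curves $a$ and $b$ that cross once. Let $\Sigma$ be the $\Z/n$-cover defined by intersection with $a$ modulo $n$. It has genus $g$. Let $\sigma$ be the deck transformation obtained by lifting $b$; it generates the deck group $G$.

The preimage of $a$ consists of $n$ disjoint nonseparating curves $a_1,\dots,a_n$. They are homologous to one another and are permuted by $\sigma$. Let $T$ be the product of the Dehn twists about them. It lifts the twist about $a$ and commutes with $\sigma$.

Let $\eta\in H^1(\Sigma,\Z/n)$ be the pullback of the class given by intersection with $b$. It is $\sigma$-invariant. The twist about $a$ changes that class by the class dual to $\pm a$, which vanishes on $\Sigma$. So $\eta$ is also $T$-invariant. Note that $\eta(a_i)=\pm1$.

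\begin{lemma}[{\cite[\S5.1]{LLSS}}]\label{lem:torus}
For the $\Sigma$-bundle $E$ over the torus with monodromy $(T,\sigma)$, the transgression of $\eta$ has order $n$.
\end{lemma}

\begin{proof}
Take a base point $x$ over a point of $b$, away from the support of $T$. Let $\delta$ be the lift of $b$ that runs from $x$ to $\sigma x$. It crosses exactly one of the curves $a_i$, once.

Lift $T$ and $\sigma$ to the automorphisms $y\mapsto T(y)$ and $y\mapsto\delta\sigma(y)\delta^{-1}$ of $\pi_1(\Sigma,x)$. Their commutator is conjugation by $T(\delta)\delta^{-1}$, a loop that is freely homotopic to $a_i^{\pm1}$. Since $\pi_1(\Sigma)$ has trivial center, this loop is a commutator in $\pi_1(E)$. If $k\eta$ extends to $E$, it must vanish on this loop. Hence $k\equiv0\pmod n$.
\end{proof}

\subsection{Kodaira fibrations of each index}

\begin{proof}[Proof of Theorem \ref{thm:index}]
The condition $d\mid g-1$ is necessary by Lemma \ref{lem:index}(1). We first realize $d=n=g-1$.

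Fix a prime $\ell>4g+2$. Let $\Gamma\subset\Mod_g$ consist of the classes that fix $\eta$ and act on $H_1(\Sigma,\Z/\ell)$ as a power of $T$. It has finite index, contains $T$, and is normalized by $\sigma$.

The group $\Gamma$ is torsion-free. Indeed, $T$ has order dividing $\ell$ on $H_1(\Sigma,\Z/\ell)$, while a periodic class has order prime to $\ell$. So a periodic element of $\Gamma$ acts trivially modulo $\ell$, and is therefore trivial.

Put $\Gamma'=\Gamma\rtimes G\subset\Mod_g$, and let $M\subset M^*$ and $\mathcal C$ be as in \S\ref{ss:moduli}. The group $G$ acts on all three. The bundle $\mathcal C_{hG}\to M_{hG}$ has monodromy group $\Gamma'$, which fixes $\eta$. Let $\beta\in H^2(M_{hG},\Z/n)$ be the transgression of $\eta$.

We check the hypotheses of Theorem \ref{thm:curves}. The boundary $M^*\setminus M$ has codimension at least $2$. Every element of $\Gamma'$ fixes the nonzero class $[a_1]\in H_1(\Sigma,\Z/\ell)$, so $\Gamma'$ contains no hyperelliptic involution. Hence $G$ acts freely on $M$ outside a set of codimension at least $2$.

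The fixed locus $\TT_g^\sigma\cong\TT_2$ is connected and is preserved by $T$. Let $F$ be the component of $M^G$ that contains its image. A path in $\TT_g^\sigma$ from a point to its $T$-translate projects to a loop $\gamma$ in $F$. Up to orientation, the restriction of $\mathcal C_{hG}$ to the torus $\gamma\times\sigma$ is the bundle of Lemma \ref{lem:torus}. So $\theta(\gamma)$ generates $\Z/n$.

Theorem \ref{thm:curves} now gives a curve $\widetilde B\to M$ with $\deg_\beta(\widetilde B/G)=1$. Since $G$ acts freely on $\widetilde B$, the morphism
$$f\colon X=(\widetilde B\times_M\mathcal C)/G\longrightarrow B=\widetilde B/G$$
is a smooth projective family of curves of genus $g$. It is not isotrivial, because $\widetilde B\to M$ is nonconstant. Its monodromy group is $\Gamma'$, because $\widetilde B$ is connected and $\pi_1(\widetilde B)\to\Gamma$ is surjective. Lemma \ref{lem:index}(1) and (2) give $\ind(f)=n$.

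Now let $d$ be any divisor of $n$. Pull $f$ back along a cyclic cover of $B$ of degree $n/d$ that is totally ramified at some point. Such a cover is surjective on $\pi_1$. So the monodromy group is unchanged, and the new index is $d$ by Lemma \ref{lem:index}(3).
\end{proof}

\subsection{An obstruction beyond the index}

\begin{proof}[Proof of Theorem \ref{thm:indexone}]
Start with an Atiyah--Kodaira fibration $X_0\to B$ \cite{At,Ko}. The surface $X_0$ is a double cover of a product $B\times C$ of curves of genus at least $2$. It is branched along disjoint graphs of maps $B\to C$. In particular $X_0\to B$ has a section.

Choose an odd prime $\ell$ with $k=(\ell-1)/2\geq g(B)$, and put $A=(\Z/\ell)^2$, with basis $e_1,e_2$. Define surjections
$$\alpha\colon\pi_1(C)\to A,\qquad\alpha'\colon\pi_1(B)\to A$$
by sending the first pair of standard generators to $(e_1,e_2)$ and to $(e_1,ke_2)$ respectively, and all other generators to $0$. Then $\alpha_*[C]$ generates $H_2(A,\Z)\cong\Z/\ell$, and $\alpha'_*[B]=k\,\alpha_*[C]$.

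Let $V\to B\times C$ be the \'etale $A$-cover defined by $\alpha-\alpha'$, and put $X=X_0\times_{B\times C}V$. The fibers of $f\colon X\to B$ are connected because $\ell$ is odd. They are \'etale covers of the fibers of $X_0$, so $f$ is a Kodaira fibration.

A continuous section of $f$ would give a continuous map $s\colon B\to C$ with $\alpha\circ s_*=\alpha'$. Then $\deg s\equiv k\pmod\ell$, so $|\deg s|\geq k\geq g(B)$. This contradicts Kneser's inequality \cite{Kn}, which gives $|\deg s|\leq (g(B)-1)/(g(C)-1)$.

It remains to compute the index. The preimage of a section of $X_0$ shows that $\ind(f)$ divides $\ell^2$.

Let $\widetilde C\to C$ be the cover defined by $\alpha$. The bundle $V\to B$ is the pullback, along $\alpha'$, of the fibration $C\simeq\widetilde C_{hA}\to BA$. The map $H_2(C,\Z)\to H_2(A,\Z)$ is surjective. So the boundary map $H_2(A,\Z)\to H_1(\widetilde C,\Z)_A$ vanishes. By naturality of \eqref{eq:five} and surjectivity of $\alpha'$, the map $H_2(V,\Z)\to H_2(B,\Z)$ is onto.

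Since $X\to V$ has degree $2$, the transfer shows that $\ind(f)$ divides $2$. Hence $\ind(f)=1$.
\end{proof}

\section{Holomorphic multisections}\label{sec:multi}

\subsection{Preimages of rational curves}
Let $\Gamma\subset\Mod_g$ be any torsion-free subgroup of finite index, and let $M\subset M^*$, $\mathcal C$ and $\lambda$ be as in \S\ref{ss:moduli}. Put $r=3g-3$. Choose a finite morphism $p\colon M^*\to\PP^r$ with $p^*\OO(1)|_M\cong\lambda^{\otimes k}$ for some $k>0$. Fix an integer
\begin{equation}\label{eq:N}
N>kg(g-1)/3.
\end{equation}

Let $V=H^0(\PP^1,\OO(N))^{r+1}$, and let $U\subset V$ be the open set of tuples without a common zero. A point $t\in U$ defines a map $c_t\colon\PP^1\to\PP^r$ of degree $N$. The evaluation map $U\times\PP^1\to\PP^r$ is smooth. For a finite morphism $Y\to\PP^r$, put
$$Y_t=Y\times_{\PP^r,\,c_t}\PP^1.$$

\begin{lemma}\label{lem:irred}
Let $Y$ be normal and irreducible, and let $Y\to\PP^r$ be finite and surjective. For general $t$, the curve $Y_t$ is smooth and connected, and its image in $Y$ avoids any given closed subset of codimension at least $2$.
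\end{lemma}

\begin{proof}
Let $\Delta\subset\PP^r$ be the branch divisor. Choose a closed set $Q\subset\PP^r$ of codimension at least $2$ that contains the image of the given subset. Enlarge $Q$ so that, outside it, $Y$ and $\Delta$ are smooth and the cover is locally of the form $z\mapsto z^e$ transversally to $\Delta$.

Consider the $t$ for which $c_t$ avoids $Q$ and $c_t^*\Delta$ is reduced. They form an open, hence connected, subset of $U$. Over it the curves $Y_t$ form a smooth proper family. It is therefore enough to find one such $t$ with $Y_t$ connected.

The preimage of a general line in $\PP^r$ is connected, by Theorem \ref{thm:bertini}. Let $c_t$ be a degree $N$ cover of that line which is unramified over its intersection with $\Delta$. Two covers of $\PP^1$ with disjoint branch loci are linearly disjoint. So $Y_t$ is connected.
\end{proof}

For general $t$, then, $B_t=(M^*)_t$ is a smooth connected projective curve with a nonconstant map to $M$. Pulling back $\mathcal C$ gives a Kodaira fibration $X_t\to B_t$ of genus $g$. Theorem \ref{thm:multi} follows from the next statement.

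\begin{theorem}\label{thm:verygeneral}
For very general $t\in U$, the fibration $X_t\to B_t$ has no holomorphic multisection.
\end{theorem}

\subsection{Rigidity of multisections}
We need a classical consequence of the Hodge index theorem.

\begin{lemma}\label{lem:height}
Let $X\to B$ be a Kodaira fibration of genus $g$ with relative canonical bundle $\omega$. For every holomorphic section $s$,
$$\deg s^*\omega\geq\frac{3\deg\lambda}{g(g-1)}.$$
\end{lemma}

\begin{proof}
Let $H=s(B)$, so that $H^2=-\omega\cdot H$. The class $\omega-(2g-2)H$ is orthogonal to a fiber, so its square is at most $0$. Expanding gives $\omega^2\leq4g(g-1)\,\omega\cdot H$. Noether's formula gives $\omega^2=12\deg\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:verygeneral}]
All our data are defined over a countable algebraically closed field. Suppose that $X_t\to B_t$ has a holomorphic multisection for some $t$ that is generic over this field. Spreading it out, we obtain:
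\begin{itemize}
\item an irreducible variety $U'$ and an \'etale map $U'\to U$, such that $B_t$ is smooth, connected and maps to $M$ for all $t\in U'$;
\item a finite \'etale cover $\mathcal B'$ of $\mathcal B=(U'\times\PP^1)\times_{\PP^r}M$, with connected fibers $B'_t$ over $U'$;
\item a morphism $s\colon\mathcal B'\to\mathcal C$ that lifts the projection $e\colon\mathcal B'\to M$.
\end{itemize}
The morphism $e$ is smooth, and $\mathcal B'$ is smooth and irreducible.

\emph{Step 1: $ds$ vanishes on $\ker(de)$.} Fix $t\in U'$. Since $\mathcal B'\to\mathcal B$ is \'etale, the restriction of $\ker(de)$ to $B'_t$ is the pullback from $\PP^1$ of the bundle
$$\mathcal K=\ker\big((V\otimes\OO_{\PP^1})\oplus T_{\PP^1}\longrightarrow c_t^*T_{\PP^r}\big).$$
On the first summand, this map is the composite of the surjections
$$V\otimes\OO_{\PP^1}\to\OO(N)^{r+1}\to c_t^*T_{\PP^r}.$$
Their kernels are $\OO(-1)^{N(r+1)}$ and $\OO$ respectively. So $\mathcal K$ has a filtration whose graded pieces are $\OO(-1)$, $\OO$ and $\OO(2)$, with multiplicities.

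Let $m$ be the degree of $B'_t\to\PP^1$. It follows that the pullback of $\mathcal K$ has no nonzero map to a line bundle on $B'_t$ of degree less than $-m$.

Because $s$ lifts $e$, its differential maps $\ker(de)$ to $s^*T_{\mathcal C/M}=s^*\omega^{-1}$. On $B'_t$ we have $k\deg\lambda=Nm$. By Lemma \ref{lem:height} and \eqref{eq:N},
$$\deg s^*\omega|_{B'_t}\geq\frac{3Nm}{kg(g-1)}>m.$$
So this map is zero.

\emph{Step 2: an \'etale multisection over $M$.} By Step 1, the closure of $s(\mathcal B')$ in $\mathcal C$ is an irreducible variety of dimension $r$ that dominates $M$. Let $Y$ be the normalization of $M^*$ in its function field. Since $\mathcal B'$ is normal and $Y\to M^*$ is finite, the rational map $\mathcal B'\dashrightarrow Y$ is a morphism. For each $t\in U'$ we obtain maps
$$B'_t\to Y_t\to B_t.$$

For general $t$, the curve $Y_t$ is smooth and connected by Lemma \ref{lem:irred}. The composite above is \'etale, so $Y_t\to B_t$ is \'etale. This map is a base change of $Y\to M^*$. Hence the image of $B_t$ in $M$ misses the branch locus of $Y\to M^*$.

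On the other hand, $B_t$ meets every divisor in $M^*$, because $c_t(\PP^1)$ meets every divisor in $\PP^r$. So the branch locus in $M$ contains no divisor. By purity, $Y|_M\to M$ is \'etale.

\emph{Step 3: conclusion.} By construction there is a rational map $Y|_M\dashrightarrow\mathcal C$ over $M$. Its source is smooth, and the fibers of $\mathcal C\to M$ are proper and contain no rational curves. So it is a morphism.

Teichm\"uller space is simply connected, so $\TT_g\to M$ lifts to $Y|_M$. We obtain a holomorphic section of the universal curve over $\TT_g$. By Hubbard's theorem \cite{Hu}, no such section exists when $g\geq3$.
\end{proof}

\end{document}
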